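\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\head}[1]{\smallskip\par\textbf{#1.} }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The cold ion limit of the 3d Vlasov-Poisson system for all time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

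\begin{abstract}
We study the Vlasov-Poisson system for ions on $\R^3$ near a homogeneous equilibrium with small thermal speed $\theta$, for perturbations whose size does not depend on $\theta$. If the equilibrium is compactly supported and radially nonincreasing, we prove that the pressureless Euler-Poisson system describes the kinetic solution up to an error $O(\theta)$, uniformly for all $t\geq0$, and that the ion-acoustic wave is never Landau damped. If the equilibrium is Maxwellian, the wave persists until time $\exp(c/\theta^2)$ and is lost by time $\exp(C/\theta^2)$. The results hold for all bounded weak solutions satisfying the free energy inequality. The proof combines a modulated energy-Casimir functional with a kinetic corrector and dispersive decay.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and Main Result}
Collisionless ions in a background of thermalized electrons obey the Vlasov-Poisson system
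\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\qquad e^\Phi-\Delta\Phi=\rho,\qquad (x,v)\in\R^3\times\R^3.
\end{equation}
Here $f\geq0$ is the distribution of the ions, $\rho=\int f\,dv$ and $j=\int vf\,dv$ are their density and current, and $\Phi$ is the electric potential. The system has the steady states
\[
\mu(v)=\theta^{-3}M(v/\theta),\qquad\Phi=0,
\]
where $\theta$ is the thermal speed and $\theta^2$ the temperature. Throughout, $M\geq0$ is bounded, radial, nonincreasing and of mass one, and we are in one of two cases:
\begin{itemize}
\item[(C)] $M$ is supported in the unit ball (no smoothness is required);
\item[(G)] $M(z)=(2\pi)^{-3/2}e^{-|z|^2/2}$ is the Maxwellian.
\end{itemize}

The cold plasma approximation sets $\theta=0$ and $f=n\,\delta_{v=u}$. It leads to the pressureless Euler-Poisson system
\begin{equation}\label{EP}
\partial_tn+\dv(nu)=0,\qquad\partial_tu+u\cdot\nabla u=-\nabla\phi,\qquad e^\phi-\Delta\phi=n,
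\end{equation}
with conserved energy $\mathcal E=\int\frac12n|u|^2+\frac12|\nabla\phi|^2+e^\phi(\phi-1)+1$. Ertzbischoff, Jurja and Widmayer \cite{EJW} recently proved that small irrotational perturbations of $(1,0,0)$ are global and disperse. (They also report a concurrent proof by Song. The case with pressure is due to Guo and Pausader \cite{GP}.) They observe that this is a stability statement for the zero temperature state of \eqref{VP}, within the class of monokinetic solutions.

We ask whether these global dynamics survive at positive temperature. When $\theta>0$ the thermal energy is infinite, phase mixing sets in at time $1/\theta$, and some waves resonate with particles. Our main result answers the question for all time in case (C), and finds the lifetime of the wave in case (G). We write $\norm{\cdot}_{H^1}=\norm{\br\nabla\,\cdot}_{L^2}$.

\begin{thm}\label{main}
Let $(n,u,\phi)$ be a nonconstant global solution of \eqref{EP} with small Schwartz data, as in Proposition \ref{prop:EJW}. For $\theta$ small, let $f$ be any finite free energy solution of \eqref{VP} with
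\begin{equation}\label{data}
f(0,x,v)=n(0,x)\,\mu(v-u(0,x)).
\end{equation}
At least one such solution exists. Let $\phi_\theta$ be the dispersing wave defined in \eqref{warm}. The following hold with constants independent of $\theta$ and $f$.
\begin{enumerate}
\item[(a)] In case \emph{(C)}, for all $t\geq0$,
\begin{align}
\norm{\Phi-\phi}_{L^3\cap L^6}+\norm{\rho-n}_{W^{-3,3}}+\norm{j-nu}_{W^{-3,3}}&\leq C\theta,\label{main1}\\
\norm{\Phi-\phi_\theta}_{H^1}&\leq C\theta.\label{main2}
\end{align}
Moreover, the field keeps its energy:
\begin{equation}\label{main3}
\limsup_{t\to\infty}\big|\norm{\Phi(t)}_{H^1}-\sqrt{\mathcal E}\,\big|\leq C\theta.
\end{equation}
\item[(b)] In case \emph{(G)}, for every $\nu>0$ the bounds \eqref{main1}--\eqref{main2} hold for $t\leq\exp(\theta^{-2+\nu})$, with $C=C_\nu$. For every $\varepsilon>0$ they hold with right-hand side $\varepsilon$ for $t\leq\exp(c_\varepsilon/\theta^2)$. On the other hand, there are $c_*,C_*>0$, independent of $\nu$ and $\varepsilon$, such that
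\begin{equation}\label{main4}
\norm{\Phi(t)-\phi_\theta(t)}_{H^1}\geq c_*\quad\text{for some }t\leq\exp(C_*/\theta^2).
\end{equation}
\end{enumerate}
\end{thm}

In (b), the smallness of $\theta$ and a frequency cutoff in $\phi_\theta$ depend on $\nu$ or $\varepsilon$. More general statements are given in Section \ref{sec:precise}. We first comment on the result and its context.

\head{(1) The two approximations}
Cold waves have frequency $\Lambda(\xi)=|\xi|/\br\xi$, while those of \eqref{VP} have frequency $\Lambda(\xi)+O(\theta^2)$. The cold flow therefore gets out of phase at times of order $\theta^{-2}$, and $\phi_\theta$ is obtained from it by correcting this phase. In $L^p$ with $p\geq3$ the phase error is hidden by dispersion, which explains \eqref{main1}. In particular, in case (C) we have $\norm{\Phi(t)}_{L^6}\lesssim\br t^{-1}+\theta$ for all time, although the $H^1$ norm does not decay.

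\head{(2) Data and solutions}
The amplitude of the wave is fixed as $\theta\to0$. Thus \eqref{data} is a large perturbation of $\mu$: in case (C) the two have disjoint velocity supports wherever $|u(0,x)|>2\theta$. Theorem \ref{thm:stab} covers all data that are close to the cold flow in free energy. They may be discontinuous, carry vorticity or contain several streams. The cold flow itself need not be small, provided it disperses.

\head{(3) Related works on the cold limit}
The modulated energy method goes back to Brenier \cite{Bre}, and was applied to cold ions by Han-Kwan \cite{HK1,HK2}. Baradat, Ertzbischoff and Han-Kwan \cite{BEHK} justify the monokinetic limit through a multiphasic formulation. These results concern bounded time intervals, in the scaling considered. To our knowledge, Theorem \ref{main} is the first derivation of \eqref{EP} from \eqref{VP} that is uniform in time.

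\head{(4) Related works on Landau damping}
Nonlinear damping for screened interactions on $\R^3$ is known for Penrose stable equilibria \cite{BMM,HKNR,HNX}. The smallness required there depends on the Penrose margin. For small $\theta$ this margin is $O(e^{-c/\theta^2})$ in case (G) and zero in case (C). For the linearized electron system, the absence of damping near compactly supported equilibria was found in \cite{GS} and analyzed in \cite{Ng1}; \eqref{main3} is a nonlinear counterpart for ions. Nonlinear results in the presence of weakly damped oscillations include \cite{IPWW,Max} for electrons and \cite{Ng2} for the relativistic Vlasov-Klein-Gordon system. They treat small smooth perturbations of a fixed equilibrium. Part (b) confirms, at fixed amplitude and up to the constant in the exponent, the lifetime predicted by Landau's linear formula.

\head{(5) What is not proved}
We do not show that the remainder of size $\theta$ decays as $t\to\infty$. In case (G) we do not know whether the left-hand side of \eqref{main1} stays small after the wave has been damped.

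\subsection{Outline of the Proof}
We do not estimate characteristics or derivatives of $f$. We only test \eqref{VP} against smooth functions and use the free energy inequality.

\head{Modulated free energy}
The monotonicity of $\mu$ gives a nonnegative energy-Casimir functional \cite{HMRW,MP}, which is finite although the thermal energy is not. We modulate it by a smooth flow $(u,\phi)$. Functionals of this kind appear in the quasineutral limit in \cite{HKH}. In the time derivative, the terms that are quadratic in the error have coefficients such as $\norm{\nabla u}_{L^\infty}$, which are integrable in time by dispersion. One term is only linear in the error:
\[
\iint\big(f-\mu(v-u)\big)\,(v-u)\otimes(v-u):\nabla u\,dv\,dx.
\]
It involves $\norm{\nabla u}_{L^2}$, which does not decay, and it limits the classical argument to $t\ll1/\theta$.

\head{The kinetic corrector}
We remove this term by adding to the functional a linear expression $\theta^2\iint h\,\Gamma$. Here $h$ is the perturbation in the variable $z=(v-u)/\theta$, and $(\partial_t+\theta z\cdot\nabla)\Gamma\approx z\otimes z:\nabla u$. This creates a new term, linear in the field error. It cancels when the reference wave follows the kinetic dispersion relation. Correctors in relative energy arguments have been used for plasma oscillations \cite{Mas} and for dispersing sound waves \cite{FN}. Ours depends on velocity, and makes every remaining error integrable on $[0,\infty)$.

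\head{Resonances}
Solving for $\Gamma$ requires that no particle move with the phase velocity of the reference wave, which is about $\br\xi^{-1}$. We ensure this by cutting off that wave at a frequency $K\ll1/\theta$. The discarded frequencies, the filamentation of $f$ and any echoes all belong to the error, whose energy the functional controls for all time. For a Maxwellian we also cut off $\Gamma$ at $|z|\sim\sqrt{\log t}$. This is possible until $\theta K\sqrt{\log t}\sim1$.

\head{Damping}
At later times the reference wave is very small in $L^\infty$. Against a test function that small, the nonlinear terms of \eqref{VP} are negligible over a full linear damping time. Duality with the linearized equation then shows that $\Phi$ is, on average, almost orthogonal to the wave.

\subsection{Plan of the Article}
Section \ref{sec:setup} contains the definitions and precise statements, and reduces them to the later sections. Section \ref{sec:wave} proves decay for the reference wave. Section \ref{sec:mod} contains the main estimate, and Section \ref{sec:damp} the damping argument. Section \ref{sec:aux} collects coercivity and elliptic bounds. Appendix \ref{app} constructs solutions.

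\section{Set-up and Main Result}\label{sec:setup}

\subsection{Free Energy and Solutions}
Fix $A\geq\sup M$. We consider distributions with $0\leq f\leq A\theta^{-3}$. Let $r_s$ be the radius of the ball $\{M>s\}$, with $r_s=0$ for $s\geq\sup M$. Set $e(s)=r_s^2/2$ in case (C) and $e(s)=\log(M(0)/s)$ in case (G). In both cases $e(s)=r_s^2/2$ for $s<\sup M$, and $e(s)\leq0$ otherwise. Define
\[
\cc(z,y)=\int_{M(z)}^y\Big(\frac{|z|^2}2-e(s)\Big)ds\geq0.
\]
This function is convex in $y$. In case (G) it is the entropy density $y\log(y/M)-y+M$. For a vector field $u$ put
\begin{equation}\label{Fk}
F(x,z)=\theta^3f(x,u(x)+\theta z),\qquad h=F-M,\qquad k(x)=\int\cc(z,F)\,dz,\qquad\KK=\theta^2\int k\,dx.
\end{equation}
If $\KK<\infty$, the Poisson equation has a unique solution $\Phi=\Phi[\rho]$ in the class of Lemma \ref{lem:poisson}. The \emph{modulated free energy} is
\[
\HH(f|u,\phi)=\KK+W(\Phi|\phi),\qquad W(\Phi|\phi)=\int\tfrac12|\nabla(\Phi-\phi)|^2+e^\Phi(\Phi-\phi)-e^\Phi+e^\phi,
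\]
and the \emph{free energy} is $\HH(f)=\HH(f|0,0)$. Let $W^*(\phi)=\int\frac12|\nabla\phi|^2+e^\phi-1-\phi$. The part of $\int\cc(z,F)dz$ involving $e$ is invariant under translations in $z$. Together with the Poisson equation this gives, for $u,\phi\in H^\infty$,
\begin{equation}\label{shift}
\HH(f|u,\phi)-\HH(f)=\int\Big(\tfrac12\rho|u|^2-u\cdot j-(\rho-1)\phi\Big)dx+W^*(\phi).
\end{equation}

\begin{defn}\label{def:sol}
A \emph{finite free energy solution} is a weak-$*$ continuous map $t\mapsto f(t)$ on $[0,\infty)$ such that $0\leq f\leq A\theta^{-3}$,
\[
\HH(f(t))\leq\HH(f(0))<\infty\quad\text{for all }t\geq0,
\]
and the Vlasov equation holds in distributions with $\Phi=\Phi[\rho]$.
\end{defn}

Such a solution exists for all data of finite free energy, by Proposition \ref{prop:exist}.

\subsection{Cold Flows and Warm Waves}
To an irrotational solution of \eqref{EP} we associate the complex unknown and its profile
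\[
U=\br\nabla^{-1}(n-1)+i|\nabla|^{-1}\dv u,\qquad\UU(t)=e^{-it\Lambda}U(t).
\]
Then $n=1+\br\nabla\re U$ and $u=-\nabla|\nabla|^{-1}\im U$. With $V=(n-1,u,\phi)$, the system becomes
\begin{equation}\label{Ueq}
\begin{gathered}
\partial_tU=i\Lambda U+N(V),\\
N(V)=-\br\nabla^{-1}\dv((n-1)u)+i|\nabla|\Big(\tfrac12|u|^2-\br\nabla^{-2}(e^\phi-1-\phi)\Big).
\end{gathered}
\end{equation}

\begin{defn}
A \emph{dispersive cold flow} is an irrotational solution of \eqref{EP} with $\inf n>0$ and $V\in C^1(\R_+;H^s)$ for all $s$, such that for some $p_0\in(6,\infty)$ and all $s$
\[
\sup_{t\geq0}\norm{\UU(t)}_{H^s\cap W^{s,p_0'}}<\infty.
\]
We set $\alpha=3(\frac12-\frac1{p_0})\in(1,\frac32)$.
\end{defn}

\begin{prop}\label{prop:EJW}
If $n(0)-1$ and $\psi_0$ are sufficiently small multiples of given Schwartz functions and $u(0)=\nabla\psi_0$, then the solution of \eqref{EP} is a dispersive cold flow.
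\end{prop}

\begin{proof}
We use \cite[Theorems 1.1 and 2.5, Proposition 4.1, Appendix A]{EJW}. The solution is global and bounded in every $H^s$, $n$ stays close to $1$, and $\mathcal Z=\Lambda^{-1}\UU$ is bounded in the $X$-norm of that paper. As shown in the proof of Proposition 3.1 there, the last bound gives
\[
\norm{P_l\mathcal Z(t)}_{L^2(S_{i,l})}\lesssim2^{-8l^+}2^{-(1+\beta)(i+l)}2^{-\gamma l^-},\qquad i\geq\max(0,-l),
\]
with $\beta\in(0,\frac15)$ and $\beta+\gamma<0$. Here $P_l$ localizes to $|\xi|\sim2^l$, $l^+=\max(l,0)$, $l^-=\min(l,0)$, and $S_{i,l}$ is the shell $|x|\sim2^i$ (a ball for the smallest $i$).

Take $a\in(1,1+\beta)$ and $\frac1q=\frac12+\frac a3$, so that $q<\frac65$. H\"older's inequality and summation in $i$ give $\norm{P_l\UU}_{L^q}\lesssim2^{(1-a-\gamma)l^-}2^{-9l^+}$. This is summable in $l$, since $1-a-\gamma>0$. Interpolation with the $H^s$ bounds controls $\UU$ in every $W^{s,p_0'}$, for any $p_0'\in(q,\frac65)$.
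\end{proof}

We now define the reference wave. Let $\chi$ be smooth and radial, with $0\leq\chi\leq1$, $\chi=1$ on the unit ball and $\chi=0$ outside the ball of radius $2$. Choose a frequency cutoff $1\leq K\leq\theta^{-1/4}$, and put
\[
R_*=\frac1{20\,\theta K},\qquad Q(y)=\int_{|z|\leq R_*}M(z)\big((1+yz_1)^{-2}-1\big)dz\quad\text{for }|y|\leq5\theta K.
\]
Let $G(y)\geq1$ solve $G^2=1+Q(y/G)$ (see Lemma \ref{lem:symbol}), and define
\[
g(\xi)=1+\chi(\xi/2K)\big(G(\theta\br\xi)-1\big),\qquad\omega(\xi)=\Lambda(\xi)g(\xi).
\]
In case (C), for small $\theta$ and $|\xi|\leq2K$, this $\omega$ solves the exact kinetic dispersion relation
\[
\br\xi^2=|\xi|^2\int\frac{\mu(v)}{(\omega+v\cdot\xi)^2}\,dv.
\]
We identify symbols with Fourier multipliers. The \emph{warm wave} is
\begin{equation}\label{warm}
\begin{gathered}
U_\theta(t)=e^{it\omega}\chi(D/K)\,\UU(t),\\
n_\theta=1+\br\nabla\re U_\theta,\qquad u_\theta=-\nabla|\nabla|^{-1}g^{-1}\im U_\theta,\qquad\phi_\theta=\Phi[n_\theta].
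\end{gathered}
\end{equation}
Finally we fix a velocity cutoff and a time:
\[
R(t)=\begin{cases}2&\text{in case (C)},\\ \sqrt{20\log(e+t)}&\text{in case (G)},\end{cases}\qquad T_*=\sup\{t\geq0:\ 2R(t)\leq R_*\}.
\]
For small $\theta$ we have $T_*=\infty$ in case (C), and $T_*\geq\exp\big(10^{-5}(\theta K)^{-2}\big)$ in case (G).

\subsection{Main Result}\label{sec:precise}
Theorem \ref{main} follows from the next two statements.

\begin{thm}[Stability]\label{thm:stab}
Fix $M$, $A$, an integer $m\geq1$ and a dispersive cold flow. There are $\theta_0,\delta_0,K_0,C>0$ with the following property. Let $\theta\leq\theta_0$ and $K_0\leq K\leq\theta^{-1/4}$, and let $f$ be a finite free energy solution with
\[
\delta^2:=\HH(f(0)|u(0),\phi(0))\leq\delta_0^2.
\]
Set $\eta=\theta+\delta+K^{-m}$. Then for $0\leq t<T_*$,
\begin{align}
\HH(f(t)|u_\theta(t),\phi_\theta(t))^{1/2}+\norm{\Phi-\phi_\theta}_{H^1}&\leq C\eta,\label{stab1}\\
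\norm{\Phi-\phi}_{L^3\cap L^6}+\norm{\rho-n}_{W^{-3,3}}+\norm{j-nu}_{W^{-3,3}}&\leq C\eta.\label{stab2}
\end{align}
\end{thm}

\begin{thm}[Damping]\label{thm:damp}
In case \emph{(G)}, fix $A$, $H_0$ and $L\geq1$. There is $C$ with the following property. Let $\theta\leq1$, let $f$ be a finite free energy solution with $\HH(f(0))\leq H_0$, and let $I\subset\R_+$ be an interval of length $\tau\geq e^{C/\theta^2}$. Suppose that, for $t\in I$, the real function $w(t)$ has Fourier support in $\{L^{-1}\leq|\xi|\leq L\}$, with $\norm{w(t)}_{L^2}\leq1$ and $\norm{w(t)}_{L^\infty}\leq\tau^{-3}$. Then
\[
\Big|\frac1\tau\int_I\int\Phi\,w\,dx\,dt\Big|\leq\tau^{-1/4}.
\]
\end{thm}

Implicit constants below never depend on $\theta$, $K$, $t$ or $f$. We write
\[
\epsilon(t)=\min\big(1,\theta^2\br t+K^{-m}\big).
\]
The core of the argument is the following differential inequality, proved in Section \ref{sec:mod}.

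\begin{prop}\label{prop:key}
In the setting of Theorem \ref{thm:stab} there is a locally absolutely continuous function $Y$ on $[0,T_*)$ such that
\[
Y(t)\geq\tfrac12\HH(f(t)|u_\theta(t),\phi_\theta(t))+\theta^2,\qquad Y(0)\lesssim\eta^2,
\]
and, for almost every $t$ with $Y(t)\leq1$,
\begin{equation}\label{key}
Y'\lesssim R(t)^{5/2}\br t^{-\alpha}\,Y+(\theta+\epsilon(t))\br t^{-3/2}\sqrt Y.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
The function $R^{5/2}\br t^{-\alpha}$ is integrable, and $\int_0^\infty\epsilon(t)\br t^{-3/2}dt\lesssim\theta+K^{-m}$. Gr\"onwall's lemma gives $\sqrt Y\lesssim\eta$ as long as $Y\leq1$. If $\theta_0$, $\delta_0$ and $1/K_0$ are small, this condition never fails. Lemma \ref{lem:moments} now gives \eqref{stab1}, as well as
\[
\norm{\rho-n_\theta}_{H^{-2}}+\norm{j-n_\theta u_\theta}_{H^{-2}}\lesssim\eta.
\]
For $3\leq p\leq6$, Lemma \ref{lem:wave} bounds $(n_\theta-n,u_\theta-u,\phi_\theta-\phi)$ in $L^p$ by $C\epsilon(t)\br t^{-1/2}\lesssim\eta$. Since $H^1\subset L^3\cap L^6$ and $H^{-2}\subset W^{-3,3}$, we obtain \eqref{stab2}.
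\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $A\geq\sup n(0)\cdot\sup M$. For the data \eqref{data} we have $\Phi(0)=\phi(0)$ and $F=n(0)M$. Hence $k\leq\frac12|n(0)-1|$ in case (C), and $k\lesssim|n(0)-1|^2$ in case (G). Thus $\delta\lesssim\theta$, and $\HH(f(0))\lesssim1$ by \eqref{shift}.

The upper bounds follow from Theorem \ref{thm:stab}. In (a) take $K=\theta^{-1/4}$ and $m=4$. For the first claim of (b) assume $\nu\leq\frac34$, and take $K=\theta^{-\nu/3}$ and $m\geq3/\nu$. For the second take $m=1$ and $K$ large, depending on $\varepsilon$.

By Lemma \ref{lem:wave}, $\norm{\partial_t\UU}_{H^s}\lesssim\br t^{-3/2}$, so $\UU(t)$ has a limit $\UU_\infty$ in every $H^s$. Letting $t\to\infty$ in the conserved energy gives $\mathcal E=\frac12\norm{\UU_\infty}_{L^2}^2$. The Poisson equation and Lemma \ref{lem:wave} give
\begin{equation}\label{asym}
\br\nabla\phi_\theta(t)=\re\,e^{it\omega}\chi(D/K)\UU_\infty+O_{L^2}(\br t^{-1/2}).
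\end{equation}
For $\psi\in L^2$ and the unitary Fourier transform,
\begin{equation}\label{cross}
\norm{\re e^{it\omega}\psi}_{L^2}^2=\tfrac12\norm\psi_{L^2}^2+\tfrac12\re\int e^{2it\omega}\hat\psi(\xi)\hat\psi(-\xi)\,d\xi.
\end{equation}
Since $\omega$ is a smooth function of $|\xi|$ with positive derivative, the last integral tends to zero by the Riemann-Lebesgue lemma. Together with \eqref{main2} and $\norm{(1-\chi(D/K))\UU_\infty}_{L^2}\lesssim K^{-4}$, this proves \eqref{main3}.

For \eqref{main4}, choose a smooth radial multiplier $0\leq P\leq1$, supported in some annulus $\{L^{-1}\leq|\xi|\leq L\}$, such that $c_*:=\frac12\norm{P\br\nabla^{-1}\UU_\infty}_{L^2}>0$. We may assume $K\geq L$. Let $\tau=e^{C/\theta^2}$ be as in Theorem \ref{thm:damp}, and let $I=[\tau^3,\tau^3+\tau]$. By Lemma \ref{lem:wave}, that theorem applies to a fixed multiple of $P^2\phi_\theta$. The average over $I$ of the oscillating term in \eqref{cross} is $O(1/\tau)$ on the annulus. Hence, by \eqref{asym},
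\[
\frac1\tau\int_I\norm{P(\Phi-\phi_\theta)}_{L^2}^2\,dt\geq\frac1\tau\int_I\norm{P\phi_\theta}_{L^2}^2\,dt-C\tau^{-1/4}=2c_*^2-o(1)
\]
as $\theta\to0$. This proves \eqref{main4}.
\end{proof}

The loss of the wave is not caused by our choice of phase. The last argument applies to any function, in place of $\phi_\theta$, that is bounded in $L^2$, is $O(1/t)$ in $L^\infty$, and keeps a fixed amount of $L^2$ norm in a fixed frequency annulus.

\section{Linear Decay and the Warm Wave}\label{sec:wave}

\begin{lem}\label{lem:symbol}
The function $G$ is well defined, and $|\partial_\xi^\beta(g-1)|\lesssim\theta^2\br\xi^{2-|\beta|}$ for all $\beta$. For small $\theta$, as a function of $r=|\xi|$,
\begin{equation}\label{omega}
\omega'\sim\br r^{-3},\qquad-\omega''\sim r\br r^{-5},\qquad|\omega'''|\lesssim\br r^{-5}.
\end{equation}
\end{lem}

\begin{proof}
We have $|yz_1|\leq\frac14$ in the integral defining $Q$. So $Q$ is even and convex, $Q(0)=0$, and its derivatives are bounded by moments of $M$, uniformly in $R_*$. For $G\geq1$ the map $G\mapsto G^2-Q(y/G)$ has derivative at least $2$, and its value at $G=1$ is at most $1$. Hence $G(y)$ exists, is smooth and even, has bounded derivatives, and $G(0)=1$. This gives the bounds on $g-1$.

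The function $\omega-\Lambda=\Lambda(g-1)$ extends to a smooth odd function of $r$, supported in $|r|\leq4K$. Its derivative of order $i$ is $O(\theta^2\br r^{2-i})$, hence $O(\theta\br r^{-2-i})$ because $\theta^2K^4\leq\theta$. By oddness its second derivative is also $O(\theta r\br r^{-5})$. Since $\Lambda'=\br r^{-3}$ and $\Lambda''=-3r\br r^{-5}$, \eqref{omega} follows.
\end{proof}

\begin{prop}\label{prop:decay}
For $s\geq0$ and $2\leq p\leq p_0$,
\[
\norm{e^{it\omega}\psi}_{W^{s,p}}+\norm{e^{it\Lambda}\psi}_{W^{s,p}}\lesssim\br t^{-3(\frac12-\frac1p)}\norm\psi_{H^{s+7}\cap W^{s+7,p_0'}}.
\]
\end{prop}

\begin{proof}
We follow the radial argument of \cite{GPW}, which uses only \eqref{omega}. Let $t\geq1$. For a bump function $\varphi$ supported in $r\sim1$, the kernel at frequency $2^l$ is a multiple of
\[
\int_0^\infty e^{it\omega(r)}\,\frac{\sin(r|x|)}{r|x|}\,\varphi(2^{-l}r)\,r^2dr.
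\]
Let $c$ be a small constant. If $|x|\geq ct2^{-3l^+}$, van der Corput's lemma bounds the integral by
\[
C2^l|x|^{-1}\big(t2^{l-5l^+}\big)^{-1/2}\lesssim t^{-3/2}2^{(l+11l^+)/2}.
\]
Otherwise write $\sin(r|x|)/(r|x|)=\frac12\int_{-1}^1e^{iyr|x|}dy$. The phase then has derivative of size $t2^{-3l^+}$. Two integrations by parts give $C2^{3l}(1+t2^{l-3l^+})^{-2}$, which obeys the same bound. Interpolation with $L^2$ and summation in $l$ prove the case $p=p_0$. Sobolev embedding covers $t\leq1$, and the other values of $p$ follow by interpolation.
\end{proof}

\begin{lem}\label{lem:wave}
Let $\theta$ be small and $K\geq K_0$ large, and put $V_\theta=(n_\theta-1,u_\theta,\phi_\theta)$. For all $t\geq0$, $s\geq0$ and $2\leq p\leq p_0$,
\begin{align}
\norm{(U,U_\theta,V,V_\theta,\partial_t\phi_\theta)}_{W^{s,p}}&\lesssim\br t^{-3(\frac12-\frac1p)},\label{w1}\\
\norm{V_\theta-V}_{W^{s,p}}&\lesssim\epsilon(t)\br t^{-3(\frac12-\frac1p)}.\label{w2}
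\end{align}
In particular the functions in \eqref{w1} are $O(\br t^{-\alpha})$ in $W^{s,\infty}$. Moreover $\partial_tU_\theta=i\omega U_\theta+N_\theta$ with $\norm{N(V)}_{H^s}+\norm{N_\theta}_{H^s}\lesssim\br t^{-3/2}$. The residuals
\[
E_1=\partial_tu_\theta+u_\theta\cdot\nabla u_\theta+\nabla\phi_\theta,\qquad E_2=\partial_tn_\theta+\dv\big(n_\theta u_\theta+(g^2-1)u_\theta\big)
\]
satisfy
\begin{equation}\label{w3}
\norm{E_1}_{H^2}+\norm{E_2}_{L^2}\lesssim\epsilon(t)\br t^{-3/2}.
\end{equation}
\end{lem}

\begin{proof}
Proposition \ref{prop:decay} gives \eqref{w1} for $U$ and $U_\theta$. Write $U_\theta=S_tU$ with $S_t=e^{it(\omega-\Lambda)}\chi(D/K)$. If $\theta^2\br t\leq1$, Lemma \ref{lem:symbol} and the Mikhlin multiplier theorem give
\begin{equation}\label{St}
\norm{(S_t-1)\psi}_{W^{s,p}}+\norm{(g^{-1}S_t-1)\psi}_{W^{s,p}}\lesssim\epsilon(t)\norm\psi_{W^{s+m+8,p}}.
\end{equation}
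If $\theta^2\br t\geq1$, then $\epsilon(t)=1$ and we use the triangle inequality. This proves \eqref{w1}--\eqref{w2} for the densities and velocities. In particular $\norm{n_\theta-n}_{L^\infty}\lesssim\epsilon(t)\br t^{-\alpha}\lesssim\theta^2+K^{-m}$, so $n_\theta$ is bounded below. Lemma \ref{lem:poisson}(ii) then gives the bounds for the potentials.

The map $N$ vanishes to second order. H\"older's inequality and \eqref{w1}--\eqref{w2} with $p=4$ give
\[
\norm{N(V)}_{H^s}\lesssim\br t^{-3/2},\qquad\norm{N(V_\theta)-N(V)}_{H^s}\lesssim\epsilon(t)\br t^{-3/2}.
\]
By \eqref{Ueq} we have $N_\theta=S_tN(V)$. This yields the bound for $N_\theta$, hence \eqref{w1} for $\partial_tn_\theta$, and then for $\partial_t\phi_\theta$ by Lemma \ref{lem:poisson}(ii). Differentiating \eqref{warm} and using $\omega=\Lambda g$, we find
\[
E_1=\nabla|\nabla|^{-1}\im\big(N(V_\theta)-g^{-1}S_tN(V)\big),\qquad E_2=\br\nabla\re\big(S_tN(V)-N(V_\theta)\big).
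\]
For $p=2$, \eqref{St} holds for all $t$, and \eqref{w3} follows.
\end{proof}

\section{Modulated Free Energy Estimates}\label{sec:mod}

In this section we drop the subscript from $(n_\theta,u_\theta,\phi_\theta)$. We define $F,h,k,\KK$ by \eqref{Fk} with this $u$, and set
\[
\Psi=\Phi-\phi,\qquad J=j-\rho u=\theta\int zh\,dz.
\]
Since $M=\int_0^\infty\one_{|z|<r_s}ds$, we have $\nabla M=-z\,\varpi$ for a finite positive measure $\varpi$. It is the integral in $s$ of $r_s^{-1}$ times the surface measure on $\{|z|=r_s\}$. In case (C) it is supported in the unit ball, and in case (G) it equals $M\,dz$.

\subsection{The Corrector}
For $|z|\leq R_*$ and $|\xi|\leq4K$ we have $\theta|z\cdot\xi|\leq|\xi|/(20K)\leq\omega(\xi)/4$. We may therefore define, for $t<T_*$,
\[
\sigma(\xi,z)=-\frac{\chi(\xi/2K)\,(z\cdot\xi)^2}{|\xi|\,g(\xi)\,(\omega(\xi)+\theta z\cdot\xi)},\qquad\Gamma_0=\re\,\sigma(D,z)U_\theta,\qquad\Gamma=\chi\Big(\frac z{R(t)}\Big)\Gamma_0.
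\]
Put
\[
E_3=(\partial_t+\theta z\cdot\nabla_x)\Gamma-z\otimes z:\nabla u,\qquad b=\theta\int M\,\nabla_z\Gamma\,dz.
\]

\begin{lem}\label{lem:corr}
There are functions $a_1(t,x),a_2(t,x)\geq0$ with
\[
\norm{a_1}_{L^2}\lesssim1,\quad\norm{a_1}_{L^4}\lesssim\br t^{-3/4},\quad\norm{a_1}_{L^\infty}\lesssim\br t^{-\alpha},\quad\norm{a_2}_{L^2\cap L^\infty}\lesssim\br t^{-3/2},
\]
such that $|u|+|\nabla u|\leq a_1$ and
\begin{gather}
|\Gamma|+|\nabla_x\Gamma|+|z||\nabla_z\Gamma|\lesssim|z|^2a_1\one_{|z|\leq2R},\qquad|E_3|\lesssim|z|^2\big(a_2+a_1\one_{|z|\geq R}\big),\label{c1}\\
|b|\lesssim\theta a_1,\qquad|b+(g^2-1)u|\lesssim\theta\br t^{-2}a_1.\label{c2}
\end{gather}
\end{lem}

\begin{proof}
With $\zeta=z/R_*$ and $\hat\xi=\xi/|\xi|$, write $\sigma=\sum z_iz_l\,\sigma_{il}(\xi,\zeta)$, where
\[
\sigma_{il}=-\frac{\chi(\xi/2K)\,\hat\xi_i\hat\xi_l\,\br\xi}{g\,\big(g+(20K)^{-1}\br\xi\,\zeta\cdot\hat\xi\big)}.
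\]
The symbols $\br\xi^{-1}\partial_\zeta^\beta\sigma_{il}$ satisfy Mikhlin's condition uniformly for $|\zeta|\leq1$. Sobolev embedding in $\zeta$ gives, for $2\leq p\leq p_0$ and $|\beta|\leq1$,
\[
\Big\|\sup_{|\zeta|\leq1}\big|\partial_\zeta^\beta\sigma_{il}(D,\zeta)\psi\big|\Big\|_{L^p}\lesssim\norm\psi_{W^{1,p}}.
\]
By Sobolev embedding in $x$, the same supremum is bounded in $L^\infty$ by $\norm\psi_{W^{2,p_0}}$. Let $a_1$ be the sum of $|u|+|\nabla u|$ and of these suprema for $\psi=U_\theta$ and $\psi=\nabla U_\theta$. Let $a_2$ be their sum for $\psi=N_\theta$. Lemma \ref{lem:wave} gives the stated norms, and the first bound in \eqref{c1} follows.

On the spectrum of $U_\theta$ we have $i(\omega+\theta z\cdot\xi)\sigma=-i(z\cdot\xi)^2/(|\xi|g)$. Hence, by \eqref{warm},
\[
(\partial_t+\theta z\cdot\nabla_x)\Gamma_0=z\otimes z:\nabla u+\re\,\sigma(D,z)N_\theta.
\]
The further terms in $E_3$ come from the cutoff and are supported in $|z|\geq R$. Since $|R'|\lesssim R$, this proves the second bound in \eqref{c1}.

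On the same spectrum,
\[
\theta\nabla_z\sigma=\hat\xi\,g^{-1}\Big(\big(1+\theta z\cdot\xi/\omega\big)^{-2}-1\Big),\qquad\frac{\theta|\xi|}\omega=\frac{\theta\br\xi}g.
\]
The equation defining $G$ therefore gives $\theta\int_{|z|\leq R_*}M\nabla_z\sigma\,dz=\hat\xi\,g^{-1}(g^2-1)$. In other words,
\[
\theta\int_{|z|\leq R_*}M\,\nabla_z\Gamma_0\,dz=-(g^2-1)u.
\]
The left-hand side differs from $b$ by $O\big(\theta a_1\int_{|z|\geq R}|z|M\,dz\big)=O(\theta\br t^{-2}a_1)$. This proves \eqref{c2}.
\end{proof}

\subsection{The Modulated Identity}
Define
\[
Z(t)=\HH(f|u,\phi)-\HH(f)+\theta^2\iint h\,\Gamma\,dz\,dx+\frac{\theta^2}2\iint\Gamma^2\,d\varpi\,dx.
\]

\begin{lem}\label{lem:id}
The function $Z$ is locally absolutely continuous, and $Z'=I_1+\dots+I_6$ with
\begin{align*}
I_1&=-\int(J+b)\cdot E_1,\\
I_2&=-\int\Psi\,\big(\partial_tn+\dv(nu-b)\big),\\
I_3&=\theta^2\iint h\,\big(E_3+u\cdot\nabla_x\Gamma-(z\cdot\nabla u)\cdot\nabla_z\Gamma\big),\\
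I_4&=-\theta\iint h\,(\nabla\Psi+E_1)\cdot\nabla_z\Gamma,\\
I_5&=\theta^2\iint\Gamma E_3\,d\varpi\,dx,\\
I_6&=\int\big(\nabla\Psi\otimes\nabla\Psi-\tfrac12|\nabla\Psi|^2\mathrm{Id}\big):\nabla u-\int(e^\Psi-1-\Psi)\big(\partial_te^\phi+\dv(e^\phi u)\big).
\end{align*}
\end{lem}

\begin{proof}
For fixed $\theta$, Lemmas \ref{lem:coer} and \ref{lem:poisson} give the following bounds, uniformly in time:
\[
\int\br v^2|f-\mu|\,dv\in L^2+L^1,\qquad\int|f-\mu|\,dv,\ \nabla^2\Phi\in L^2+L^{5/3},\qquad\nabla\Phi\in L^2\cap L^{5/2}.
\]
These justify the test functions and integrations by parts below, by cutting off in $x$ and then in $v$. In particular
\[
\partial_t\rho+\dv j=0,\qquad\partial_tj+\dv\int v\otimes v\,(f-\mu)\,dv=-\rho\nabla\Phi.
\]

\textbf{Step 1: The modulation.} We differentiate \eqref{shift}. Insert $j=\rho u+J$ and
\[
\int v\otimes v\,(f-\mu)\,dv=\theta^2\int z\otimes z\,h\,dz+J\otimes u+u\otimes J+\rho\,u\otimes u.
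\]
This gives
\begin{align*}
\frac d{dt}\int\Big(\tfrac12\rho|u|^2-u\cdot j\Big)&=-\int J\cdot(\partial_tu+u\cdot\nabla u)-\theta^2\iint h\,z\otimes z:\nabla u+\int\rho u\cdot\nabla\Phi,\\
\frac d{dt}\Big(W^*(\phi)-\int(\rho-1)\phi\Big)&=-\int j\cdot\nabla\phi-\int(\rho-n)\,\partial_t\phi.
\end{align*}
The sum is
\[
-\int J\cdot E_1-\theta^2\iint h\,z\otimes z:\nabla u+\int\rho u\cdot\nabla\Psi-\int(\rho-n)\partial_t\phi.
\]
In the last two terms use $\rho-n=e^\phi(e^\Psi-1)-\Delta\Psi$ and $(e^\phi-\Delta)\partial_t\phi=\partial_tn$, and integrate by parts. We obtain
\begin{equation}\label{step1}
\begin{aligned}
\frac d{dt}\big(\HH(f|u,\phi)-\HH(f)\big)={}&-\int J\cdot E_1-\theta^2\iint h\,z\otimes z:\nabla u\\
&-\int\Psi\big(\partial_tn+\dv(nu)\big)+I_6.
\end{aligned}
\end{equation}

\textbf{Step 2: The corrector.} In the variable $z$ the Vlasov equation reads $(\partial_t+\mathcal X)F=0$, with the divergence-free field
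\[
\mathcal X=(u+\theta z)\cdot\nabla_x-\big(\theta^{-1}(\nabla\Psi+E_1)+z\cdot\nabla u\big)\cdot\nabla_z.
\]
Hence, in distributions,
\[
(\partial_t+\mathcal X)h=\theta^{-1}(\nabla\Psi+E_1)\cdot\nabla M-(z\otimes z:\nabla u)\,\varpi.
\]
Testing with $\theta^2\Gamma$ gives
\begin{equation}\label{step2}
\begin{aligned}
\frac d{dt}\,\theta^2\iint h\Gamma={}&\theta^2\iint h\,z\otimes z:\nabla u+I_3+I_4-\int(\nabla\Psi+E_1)\cdot b\\
&-\theta^2\iint\Gamma\,(z\otimes z:\nabla u)\,d\varpi\,dx.
\end{aligned}
\end{equation}
Finally, since $\int\Gamma\,z\cdot\nabla_x\Gamma\,dx=0$,
\begin{equation}\label{step3}
\frac d{dt}\,\frac{\theta^2}2\iint\Gamma^2d\varpi\,dx=\theta^2\iint\Gamma\,(z\otimes z:\nabla u)\,d\varpi\,dx+I_5.
\end{equation}
Adding \eqref{step1}, \eqref{step2} and \eqref{step3} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Set $Y(t)=\HH(f(0))+Z(t)+C_0\theta^2$.

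\textbf{Step 1: Lower bound.} By \eqref{c1} and Lemma \ref{lem:coer}(ii),
\[
\theta^2\iint|h\Gamma|\lesssim\theta^2\int\big(\sqrt k+R^{5/4}k^{3/4}\big)a_1\lesssim\theta\KK^{1/2}+\theta^{1/2}\KK^{3/4}R^{5/4}\norm{a_1}_{L^4}.
\]
The factor $R^{5/4}\norm{a_1}_{L^4}$ is bounded. By Young's inequality the left-hand side is therefore at most $\frac12\KK+C\theta^2$. Since $\HH(f(t))\leq\HH(f(0))$, a large $C_0$ gives $Y\geq\frac12\HH(f|u,\phi)+\theta^2$.

\textbf{Step 2: Initial value.} The last term of $Z$ is $O(\theta^2)$, so Step 1 gives $Y(0)\lesssim\HH(f(0)|u(0),\phi(0))+\theta^2$. Let $(n^0,u^0,\phi^0)$ be the data of the cold flow. By \eqref{shift}, at $t=0$,
\begin{align*}
\HH(f|u,\phi)-\HH(f|u^0,\phi^0)={}&\int\tfrac12\rho|u-u^0|^2-(u-u^0)\cdot(j-\rho u^0)-(\rho-n^0)(\phi-\phi^0)\\
&+O\big(\norm{\phi-\phi^0}_{H^1}^2\big).
\end{align*}
By Lemma \ref{lem:moments} and \eqref{w2} this is $O(\delta\epsilon(0)+\epsilon(0)^2)$. Thus $Y(0)\lesssim\eta^2$.

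\textbf{Step 3: The derivative.} Suppose $Y\leq1$. By Step 1 and Lemma \ref{lem:moments},
\[
\theta+\theta\norm{\sqrt k}_{L^2}+\norm\Psi_{H^1}+\norm J_{H^{-2}}\lesssim\sqrt Y,\qquad\int(e^\Psi-1-\Psi)\lesssim Y.
\]
We estimate the terms of Lemma \ref{lem:id} using Lemma \ref{lem:corr}. We have $\partial_tn+\dv(nu-b)=E_2-\dv(b+(g^2-1)u)$, so \eqref{w3} and \eqref{c2} give
\[
|I_1|+|I_2|\lesssim\big(\epsilon(t)\br t^{-3/2}+\theta\br t^{-2}\big)\sqrt Y.
\]
By \eqref{c1} and Lemma \ref{lem:coer}(i) and (iii),
\[
|I_3|\lesssim\theta^2\int(\sqrt k+k)(a_2+a_1^2)+\theta^2\int\big(k+\br t^{-2}\sqrt k\big)a_1\lesssim\br t^{-\alpha}Y+\theta\br t^{-3/2}\sqrt Y.
\]
By Lemma \ref{lem:coer}(ii),
\[
|I_4|\lesssim\theta R^{5/2}\int\sqrt k\,\big(|\nabla\Psi|+|E_1|\big)a_1\lesssim R^{5/2}\br t^{-\alpha}\sqrt Y\Big(\sqrt Y+\epsilon(t)\br t^{-3/2}\Big).
\]
Since $\int_{|z|\geq R}|z|^4d\varpi\lesssim\br t^{-2}$,
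\[
|I_5|\lesssim\theta^2\big(\norm{a_1}_{L^2}\norm{a_2}_{L^2}+\br t^{-2}\norm{a_1}_{L^2}^2\big)\lesssim\theta\br t^{-3/2}\sqrt Y.
\]
Finally $|I_6|\lesssim\br t^{-\alpha}Y$ by Lemma \ref{lem:wave}. The sum of these bounds is \eqref{key}. \qed

\section{Landau Damping in the Maxwellian Case}\label{sec:damp}

We prove Theorem \ref{thm:damp}. Write $I=[T,T+\tau]$ and extend $w$ by zero outside $I$. We denote by $C_\theta$ any constant of the form $e^{C/\theta^2}$.

\textbf{Step 1: The linear operator.} Consider
\[
\DD q(t,x)=(1-\Delta)q(t,x)-\Delta\int_0^\infty s\int\mu(v)\,q(t+s,x+sv)\,dv\,ds.
\]
On $e^{i(\lambda t+\xi\cdot x)}$ it acts by the symbol
\[
\DD(\lambda,\xi)=\br\xi^2+\theta^{-2}\kappa\Big(\frac\lambda{\theta|\xi|}\Big),\qquad\kappa(y)=\int_0^\infty se^{-s^2/2+iys}\,ds.
\]
For real $y$ we have $\kappa(0)=1$, $|\kappa^{(i)}(y)|\lesssim\br y^{-2-i}$ and $\im\kappa(y)=\sqrt{\pi/2}\,ye^{-y^2/2}$. Thus $|\DD|\geq\frac12$ if $|y|\leq c$ or $|y|\geq C/\theta$, and $|\im\DD|\geq C_\theta^{-1}$ in between. For $\im y>0$,
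\[
\kappa(y)=\frac1{\sqrt{2\pi}}\int_\R\frac{v^2e^{-v^2/2}}{v^2-y^2}\,dv,
\]
which is real only when $y$ is imaginary, and is then positive. Hence, for each $\xi\neq0$, the function $1/\DD$ is analytic and bounded in $\im\lambda>0$.

Let $\tilde\chi(\xi)$ be a smooth cutoff to a slightly larger annulus. For real $\lambda$, the derivatives up to order five of $\tilde\chi\,(1/\DD-\br\xi^{-2})$ are bounded by $C_\theta\br\lambda^{-2}$. Its space-time kernel therefore has $L^1$ norm at most $C_\theta$. By the Paley-Wiener theorem, it only involves future times. So $q=\DD^{-1}w$ has the same spatial Fourier support as $w$, vanishes for $t>T+\tau$, and satisfies
\begin{equation}\label{q}
\norm{q(t)}_{L^2}\leq C_\theta,\qquad\norm{q(t)}_{W^{1,\infty}}\leq C_\theta\tau^{-3}.
\end{equation}

\textbf{Step 2: Duality.} For $t\in I$ put $\Theta(t,x,v)=\int_0^\infty q(t+s,x+sv)\,ds$. Then $(\partial_t+v\cdot\nabla_x)\Theta=-q$ and $\Theta(T+\tau)=0$. Moreover
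\[
|\Theta|\leq C_\theta\tau^{-2},\qquad|\nabla_v\Theta|\leq C_\theta\tau^{-1}.
\]
We test the equation for $f-\mu$ with $\Theta$, and use $\rho-1=(1-\Delta)\Phi+(e^\Phi-1-\Phi)$. The terms that are linear in $\Phi$ add up to $\int\Phi\,\DD q$, and we get
\begin{equation}\label{dual}
\int_I\int\Phi w=\iint(f(T)-\mu)\,\Theta(T)-\int_I\int(e^\Phi-1-\Phi)\,q-\int_I\iint(f-\mu)\,\nabla\Phi\cdot\nabla_v\Theta.
\end{equation}
The bounds below show that these integrals converge absolutely, which justifies the use of $\Theta$ by truncation.

Take $u=0$ in \eqref{Fk}, so that $\int k\,dx\leq H_0\theta^{-2}$. By Lemmas \ref{lem:coer}--\ref{lem:moments},
\[
\int(e^\Phi-1-\Phi)\lesssim1,\qquad\iint|f-\mu||\nabla\Phi|\lesssim\int\big(\sqrt k+k^{3/5}\big)|\nabla\Phi|\leq C_\theta.
\]
So the last two terms of \eqref{dual} are bounded by $C_\theta$.

\textbf{Step 3: The boundary term.} Under the measure $\mu\,dv$, the variable $v\cdot\xi$ has a density bounded by $(\theta|\xi|)^{-1}$. Plancherel's theorem in $s$ and \eqref{q} give
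\[
\iint\mu\,\Theta(T)^2\,dv\,dx=\iint\mu\,\Big|\int_0^\tau e^{isv\cdot\xi}\hat q(T+s,\xi)\,ds\Big|^2dv\,d\xi\leq C_\theta\tau.
\]
The entropy satisfies $(F-M)y\leq\cc(z,F)+M(e^y-1-y)$ for all real $y$. Apply this with $|y|=|\Theta(T)|/\sqrt\tau\leq1$, choosing the sign of $y$ to be that of $F-M$. We obtain
\[
\iint|f(T)-\mu||\Theta(T)|\leq\sqrt\tau\int k\,dx+\frac1{\sqrt\tau}\iint\mu\,\Theta(T)^2\leq C_\theta\sqrt\tau.
\]
Thus \eqref{dual} is at most $C_\theta\sqrt\tau$ in absolute value. This is at most $\tau^{3/4}$ once $\tau\geq C_\theta^4$. \qed

\section{Coercivity and Elliptic Bounds}\label{sec:aux}

\subsection{Velocity Moments}

\begin{lem}\label{lem:coer}
Let $0\leq F(z)\leq A$, $h=F-M$, $k=\int\cc(z,F)\,dz$ and $R=R(t)$. Then
\begin{enumerate}
\item[(i)] $\int\br z^2|h|\,dz\lesssim\sqrt k+k$ and $\int|h|\,dz\lesssim\sqrt k+k^{3/5}$;
\item[(ii)] $\int_{|z|\leq2R}\br z^2|h|\,dz\lesssim\min\big(\sqrt k+R^{5/4}k^{3/4},\,R^{5/2}\sqrt k\big)$;
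\item[(iii)] $\int_{|z|\geq R}\br z^2|h|\,dz\lesssim k+\br t^{-2}\sqrt k$;
\item[(iv)] $|\int zh\,dz|\lesssim\sqrt k\,(1+\int F\,dz)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta_s$ be the symmetric difference of $\{F>s\}$ and $\{M>s\}$. Then
\[
|h|=\int_0^A\one_{\Delta_s}\,ds,\qquad\cc(z,F)\geq\frac12\int_0^A\big||z|^2-r_s^2\big|\,\one_{\Delta_s}\,ds.
\]
For $0<\lambda\leq\frac12$ consider the shell $\{z:\ ||z|^2-r_s^2|\leq\lambda\br z^2\}$. On it $\br z^2\leq2\br{r_s}^2$, and its volume is $O(\lambda\br{r_s}^3)$. Splitting into the shell and its complement gives, for any $R'\geq0$,
\begin{equation}\label{shell}
\int_{|z|\geq R'}\br z^2|h|\,dz\lesssim\frac k\lambda+\lambda\int_0^A\br{r_s}^5\,\one_{2\br{r_s}^2\geq\br{R'}^2}\,ds.
\end{equation}
The choice $R'=0$, $\lambda=\min(\sqrt k,\frac12)$ gives the first bound in (i).

For $R'=R$, the last integral in \eqref{shell} vanishes in case (C). In case (G) it is $O(e^{-R^2/5})=O(\br t^{-4})$. The choice $\lambda=\min(\br t^2\sqrt k,\frac12)$ gives (iii).

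The left-hand side of (ii) is also $O(R^5)$, hence it is $O(\sqrt k+\min(k,R^5))$. This gives (ii).

If $k\leq1$, the two remaining bounds follow from the first one in (i). If $k\geq1$, then $\int|z|^2F\lesssim k$. We conclude using $\int F\lesssim(\int|z|^2F)^{3/5}$ and $|\int zF|^2\leq\int F\int|z|^2F$.
\end{proof}

\subsection{The Poisson Equation}
The following facts are standard; compare \cite{Bou}. Part (i) applies whenever $\KK<\infty$, by Lemma \ref{lem:coer}(i).

\begin{lem}\label{lem:poisson}
\emph{(i)} Let $\rho\geq0$ with $\rho-1\in L^2+L^{5/3}$. The equation $e^\Phi-\Delta\Phi=\rho$ has a unique solution $\Phi=\Phi[\rho]\in H^1$ with $e^\Phi-1\in L^2+L^{5/3}$. It satisfies $\nabla^2\Phi\in L^2+L^{5/3}$ and $\nabla\Phi\in L^2\cap L^{5/2}$, with norms at most polynomial in $\norm{\rho-1}_{L^2+L^{5/3}}$. Moreover
\begin{equation}\label{var}
W(\Phi|0)=\max_{\psi\in H^1}\Big(\int(\rho-1)\psi-W^*(\psi)\Big).
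\end{equation}
\emph{(ii)} On a set of densities $n\geq c>0$ with $n-1$ bounded in every $H^s$, we have for $2\leq p<\infty$
\[
\norm{\Phi[n_1]-\Phi[n_2]}_{W^{s,p}}\lesssim\norm{n_1-n_2}_{W^{s,p}},\qquad\norm{\partial_t\Phi[n]}_{W^{s,p}}\lesssim\norm{\partial_tn}_{W^{s,p}}.
\]
\end{lem}

\begin{proof}
(i) On $\{|\psi|>1\}$ we have $\int\psi^2\leq(\int|\psi|)^{4/5}(\int\psi^6)^{1/5}$. Sobolev's inequality then gives
\begin{equation}\label{coerW}
\norm\psi_{H^1}\lesssim W^*(\psi)^{1/2}+W^*(\psi)^{7/10}.
\end{equation}
Since $L^2+L^{5/3}\subset H^{-1}$, the concave functional in \eqref{var} has a maximizer $\Phi$, which solves the equation. Test it with bounded nondecreasing Lipschitz functions of $\Phi$ that increase to $(e^\Phi-2)_+^{2/3}$. This gives
\[
\norm{(e^\Phi-2)_+}_{L^{5/3}}\leq\norm{(\rho-2)_+}_{L^{5/3}}.
\]
Hence $(1-\Delta)\Phi\in L^2+L^{5/3}$, and elliptic regularity gives the stated bounds. Testing with $\Phi$ identifies the maximum. Uniqueness follows from the monotonicity of the exponential.

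(ii) The maximum principle bounds $\Phi[n]$ in $L^\infty$, and then elliptic regularity bounds it in every $W^{s,\infty}$. Both estimates concern an equation $(a-\Delta)\psi=\psi_1$, with $a\geq c'>0$ bounded in every $W^{s,\infty}$. Multiplication by $|\psi|^{p-2}\psi$ gives the case $s=0$. Induction on $(1-\Delta)\psi=\psi_1+(1-a)\psi$ gives the rest.
\end{proof}

\begin{lem}\label{lem:moments}
Let $u,\phi\in H^\infty$ be bounded in $H^4$, and put $n=e^\phi-\Delta\phi$ and $\Psi=\Phi-\phi$. If $\HH=\HH(f|u,\phi)\lesssim1$, then
\[
\norm\Psi_{H^1}^2+\int(e^\Psi-1-\Psi)\lesssim\HH,\qquad\norm{\rho-n}_{H^{-2}}+\norm{j-\rho u}_{H^{-2}}\lesssim\HH^{1/2}.
\]
\end{lem}

\begin{proof}
We have $W(\Phi|\phi)=\int\frac12|\nabla\Psi|^2+e^\phi\big(e^\Psi(\Psi-1)+1\big)$, and pointwise
\[
\Psi^2+e^\Psi-1-\Psi\lesssim\big(e^\Psi(\Psi-1)+1\big)+\Psi^6.
\]
Since $\int\Psi^6\lesssim\HH^3$, the first bound follows. The bound for the density follows from
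\[
\rho-n=(e^\phi-\Delta)\Psi+e^\phi(e^\Psi-1-\Psi).
\]
In particular $\int(1+\rho)|\psi|^2\lesssim\norm\psi_{H^2}^2$, because $H^2$ is an algebra. Lemma \ref{lem:coer}(iv) then gives
\[
\int|j-\rho u||\psi|\lesssim\KK^{1/2}\Big(\int(1+\rho)|\psi|^2\Big)^{1/2}\lesssim\HH^{1/2}\norm\psi_{H^2}.\qedhere
\]
\end{proof}

\appendix
\section{Existence of Solutions}\label{app}

\begin{prop}\label{prop:exist}
If $0\leq f_0\leq A\theta^{-3}$ and $\HH(f_0)<\infty$, there is a finite free energy solution with $f(0)=f_0$.
\end{prop}

\begin{proof}
Here $\theta$ is fixed. Let $\mathbb T_\ell$ be the torus with fundamental domain $[-\ell,\ell]^3$, and let $\chi_\ell$ be an even mollifier of width $1/\ell$. On $\mathbb T_\ell$ consider the Vlasov equation with force $-\nabla\chi_\ell*\Phi_\ell$, where $e^{\Phi_\ell}-\Delta\Phi_\ell=\chi_\ell*\rho_\ell$. As data take the restriction of $f_0$, which has finite kinetic energy and, for large $\ell$, finite positive mass.

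For two densities of equal mass, monotonicity gives $\norm{\nabla(\Phi_\ell-\Phi_\ell')}_{L^2}\leq\norm{\chi_\ell*(\rho_\ell-\rho_\ell')}_{\dot H^{-1}}$. So the force and its derivatives are Lipschitz functions of the density for the $1$-Wasserstein distance. Dobrushin's fixed point argument \cite{Dob} gives a global solution $f_\ell$, transported by a measure preserving flow. It satisfies $0\leq f_\ell\leq A\theta^{-3}$ and conserves the energy and all Casimirs. Hence it conserves $\HH_\ell=\theta^2\int_{\mathbb T_\ell}k+W(\Phi_\ell|0)$.

On $\mathbb T_\ell$ we have $\norm\psi_{L^6}\lesssim\norm{\nabla\psi}_{L^2}+\ell^{-1}\norm\psi_{L^2}$. So \eqref{coerW} holds with the extra term $\ell^{-3/2}W^*(\psi)$. For bounded $\norm{\rho_\ell-1}_{L^2+L^{5/3}}$ and large $\ell$, the bounds of Lemma \ref{lem:poisson}(i) are therefore uniform in $\ell$.

In particular $\Phi_\ell(0)$ is bounded in $H^1$. Along a subsequence it converges locally weakly to some $\psi\in H^1(\R^3)$. The tails of $\rho(0)-1$ are small in $L^2+L^{5/3}$, so lower semicontinuity and \eqref{var} give
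\[
\limsup_\ell W(\Phi_\ell(0)|0)\leq\int(\rho(0)-1)\psi-W^*(\psi)\leq W(\Phi[\rho(0)]\,|\,0).
\]
Thus $\limsup_\ell\HH_\ell\leq\HH(f_0)$.

By Lemma \ref{lem:coer}, the second moments of $f_\ell(t)$ are locally bounded, and $\Phi_\ell(t)$ is bounded in $H^1\cap W^{2,5/3}_{\rm loc}$, uniformly in $t$. The equation gives equicontinuity in time. Along a further subsequence, $f_\ell(t)\rightharpoonup f(t)$ and $\rho_\ell(t)\rightharpoonup\rho(t)$ for every $t$. Rellich's theorem and uniqueness in Lemma \ref{lem:poisson} give $\Phi_\ell(t)\to\Phi[\rho(t)]$ in $H^1_{\rm loc}$. This allows us to pass to the limit in the Vlasov equation. Finally, the convexity of $\cc$ and Fatou's lemma give $\HH(f(t))\leq\HH(f_0)$ for every $t$.
\end{proof}

\end{document}
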